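\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\title{Almost all cubic graphs have almost linear size-Ramsey number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The size-Ramsey number $\hat r(H)$ is the least number of edges in a host graph whose every red/blue edge-colouring contains a monochromatic copy of $H$. For cubic graphs on $n$ vertices, Dragani\'c and Petrova proved that $\hat r(H)\le n^{3/2+o(1)}$, and Dragani\'c and Sudakov have announced the exponent $4/3$. No host chosen independently of $H$ can give a smaller exponent, even when $H$ is a random cubic graph. We prove that, nevertheless, a random cubic graph satisfies $\hat r(H)=n^{1+o(1)}$ with high probability. The same bound holds for every graph of maximum degree three without small dense subgraphs. Our host graph is built from $H$, and its basic component is an unsatisfiable $2$-SAT formula.
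\end{abstract}

\section{Introduction}\label{sec:intro}

Ramsey's theorem~\cite{Ramsey} says that for every graph $H$, a large enough complete graph is \emph{Ramsey for $H$}: however its edges are coloured with two colours, it contains a monochromatic copy of $H$. When $H$ is sparse, most edges of the complete graph may be superfluous. This led Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} to define the \emph{size-Ramsey number} $\hat r(H)$ as the least number of edges in a graph that is Ramsey for $H$. Such a graph is called a \emph{host graph}.

Beck~\cite{Beck1} showed that paths have linear size-Ramsey number. So do bounded degree trees~\cite{FP}, cycles~\cite{HKL}, and more generally graphs of bounded degree and bounded treewidth~\cite{BKMMMMP,KLWY}. Beck~\cite{Beck2} asked whether bounded degree alone suffices. R\"odl and Szemer\'edi~\cite{RS} showed that it does not, already for maximum degree three, and conjectured that some such graphs on $n$ vertices have size-Ramsey number at least $n^{1+\eps}$ for a fixed $\eps>0$. Tikhomirov~\cite{Tikhomirov} improved their lower bound to $n\exp(c\sqrt{\log n})$. The conjecture remains open; see Conlon's survey~\cite{Conlon}.

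In the other direction, Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS} proved that $\hat r(H)\le n^{2-1/\Delta+o(1)}$ for $n$-vertex graphs of maximum degree $\Delta$. For cubic graphs their exponent $5/3$ was lowered to $8/5$ by Conlon, Nenadov and Truji\'c~\cite{CNT}, and to $3/2$ by Dragani\'c and Petrova~\cite{DP}. Allen and B\"ottcher~\cite{AB} and Campos, Dahia, Marciano and Mota~\cite{CDMM} improved the bounds for larger degrees and for more colours. Most recently, Dragani\'c and Sudakov~\cite[Section~5]{DS} announced the exponent $2-2/\Delta$, which is $4/3$ in the cubic case.

In all of these results one host serves every graph of the given order and maximum degree, and for such hosts the exponent $4/3$ cannot be improved. Indeed, by the counting argument of Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi~\cite{ACKRRS}, a graph that contains even a constant proportion of the cubic graphs on $n$ vertices has $\Omega(n^{4/3})$ edges. As noted in~\cite{DP}, a better bound needs different hosts for different graphs. The obstruction comes from typical cubic graphs, which have linear treewidth and no evident structure for a host to exploit. They are therefore natural candidates for the conjecture of R\"odl and Szemer\'edi. We show that their size-Ramsey number has the smallest possible exponent.

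\begin{theorem}\label{thm:random}
Let $H$ be a uniformly random cubic graph on $n$ vertices, where $n$ is even. Then with high probability\footnote{That is, with probability tending to $1$ as $n\to\infty$. We abbreviate this to w.h.p.} $\hat r(H)=n^{1+o(1)}$.
\end{theorem}

We use only one property of the random graph. Call an $n$-vertex graph \emph{$\eta$-sparse} if every set $S$ of at most $n^{1-\eta}$ vertices spans at most $(1+\eta)|S|$ edges.

\begin{theorem}\label{thm:sparse}
For every $\eps>0$ there is $\eta>0$ such that, for all large $n$, every $\eta$-sparse graph $H$ with $n$ vertices and maximum degree at most three satisfies $\hat r(H)\le n^{1+\eps}$.
\end{theorem}

Thus any graphs of maximum degree three that confirm the conjecture of R\"odl and Szemer\'edi must contain small dense subgraphs, as the graphs in~\cite{RS,Tikhomirov} do. We do not improve the worst-case bound over all cubic graphs. Without the sparseness assumption, however, an almost linear host still yields almost all of $H$.

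\begin{theorem}\label{thm:approx}
Let $\eps>0$ and let $n$ be large. For every connected graph $H$ with $n$ vertices and maximum degree at most three, there is a graph with at most $n^{1+\eps}$ edges whose every $2$-colouring contains a monochromatic copy of $H-Z$ for some set $Z$ of at most $\eps n$ vertices.
\end{theorem}

Section~\ref{sec:outline} sketches the argument and Section~\ref{sec:prelim} collects standard tools. In Section~\ref{sec:decomposition} we arrange the vertices of $H$ into boundedly many layers, and in Section~\ref{sec:host} we construct hosts for layered graphs. The three theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:conclusion} contains a further application and some open problems.

\section{Proof outline}\label{sec:outline}

The host has to depend on $H$, so it is natural to assemble it from blow-ups of $H$. If these are edge-disjoint, the adversary can colour each of them badly. We must make them overlap in such a way that spoiling one helps another, and we can afford only $n^{o(1)}$ of them.

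We do this first for \emph{layered} graphs, whose vertices are split into boundedly many layers so that each vertex has at most two neighbours in earlier layers. These neighbours are its \emph{parents}. Suppose that all layers but the last have been embedded. To finish in red we need red common neighbours for a prescribed collection of pairs, and to finish in blue we need blue common neighbours for another collection. Consider a host vertex $x$, and regard the colours of the edges at $x$ as Boolean variables. The statement that $x$ is of no use to a pair $\{y,z\}$ from the red collection is the clause `$xy$ is blue or $xz$ is blue', and similarly for the blue collection. Two odd cycles of such clauses with a common vertex can form an unsatisfiable formula. If $x$ is joined to all their vertices, then it is useful to some pair in every colouring.

This formula has just one more clause than it has variables. For that reason, long versions of it occur in abundance even when there are only $n^{1+\eps}$ pairs, and their presence asks nothing of $H$. We attach new vertices to a random sample of these formulas, and show that in one of the two colours almost all prescribed pairs get a common neighbour (Lemma~\ref{lem:bowtie}). A recursion on the numbers of red and blue layers, in the manner of Erd\H{o}s and Szekeres~\cite{ES}, gives a monochromatic homomorphic image of almost all of any layered graph (Lemma~\ref{lem:layers}). Dependent random choice then turns homomorphisms with small fibres into embeddings (Lemma~\ref{lem:blowup}).

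Two difficulties remain. First, a cubic graph is not layered, since a vertex in the last layer would have three parents. As homomorphic images suffice, we may identify two neighbours of a vertex. Doing so at well-chosen places makes a sparse cubic graph layered (Lemma~\ref{lem:fold}).

Second, the colouring determines an exceptional set of up to $n^{1-\delta}$ vertices that we fail to embed. We therefore apply the construction to a larger layered graph $F$, which contains a homomorphic image of $H$ after any such set is deleted (Proposition~\ref{prop:tolerant}). Since $H$ is sparse, its damaged part is close to a forest and can be mapped into a de Bruijn network. The trees surrounding that part are folded into paths, which connect the network to the rest of $H$. The number of layers of $F$ does not depend on $\delta$, so the constants can be chosen in the right order.

\section{Preliminaries}\label{sec:prelim}

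\noindent\textbf{Notation.} A \emph{colouring} of a graph is a colouring of its edges with the colours $1$ and $2$. A graph is \emph{subcubic} if its maximum degree is at most three. We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$, and $e(S)$ for the number of edges spanned by a set $S$. The \emph{blow-up} $G\{s\}$ is obtained by replacing each vertex $x$ of $G$ by an independent set $V_x$ of size $s$, and each edge by a complete bipartite graph.

The \emph{multiplicity} of a map is the largest size of the preimage of a point. A \emph{list assignment} from $A$ to $B$ gives each $a\in A$ a non-empty set $L(a)\subseteq B$. It has \emph{width} at most $w$ if every list has at most $w$ elements and every element of $B$ lies in at most $w$ lists. For $S\subseteq A$ we put $L(S)=\bigcup_{a\in S}L(a)$. A parameter is \emph{large} if it exceeds a suitable function of the constants fixed before it, and the $O(\cdot)$ notation may depend on those constants.

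\subsection{Probabilistic tools}

We use the following forms of Chernoff's inequality and of the Lov\'asz Local Lemma; see~\cite{AS}. The second is the general Local Lemma with each event given a weight equal to twice its probability.

\begin{lemma}\label{lem:chernoff}
If $X$ is a binomial random variable with mean at most $\mu$, then $\Pr[X\ge 2\mu]\le e^{-\mu/3}$.
\end{lemma}

\begin{lemma}\label{lem:LLL}
Consider finitely many independent random variables and finitely many events, each determined by a non-empty set of at most $s$ of the variables. Suppose that for each variable, the probabilities of the events that use it sum to at most $1/(4s)$. Then with positive probability none of the events occurs.
\end{lemma}

\subsection{Random regular graphs}

Since $2\sqrt{15}<8$, Friedman's theorem on the eigenvalues of random regular graphs gives the following.

\begin{theorem}[\cite{Friedman}]\label{thm:expander}
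For every large $N$ there is a $16$-regular graph on $N$ vertices whose adjacency eigenvalues, apart from the largest, all lie in $[-8,8]$.
\end{theorem}

The next lemma is a standard first moment calculation.

\begin{lemma}\label{lem:random-sparse}
For fixed $d\ge3$ and $\eta>0$, a uniformly random $d$-regular graph on $n$ vertices is w.h.p.\ $\eta$-sparse.
\end{lemma}

\begin{proof}
We may work in the configuration model, which gives a simple graph with probability bounded away from zero~\cite{Bollobas}. Fix a set of $s\le n^{1-\eta}$ vertices and reveal the partners of its $ds$ half-edges one at a time. Each partner lies in the set with conditional probability at most $2s/n$. The expected number of $s$-sets spanning more than $(1+\eta)s$ edges is therefore at most
\[
\Big(\frac{en}{s}\Big)^s\,2^{ds}\Big(\frac{2s}{n}\Big)^{(1+\eta)s}\le\big(O(n^{-\eta^2})\big)^s .
\]
The sum of these bounds over $s\ge1$ tends to zero.
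\end{proof}

\section{Graph decomposition}\label{sec:decomposition}

\begin{defin}
A graph is \emph{$k$-layered} if its vertex set is partitioned into independent sets $V_0,\dots,V_k$, possibly empty, such that each $v\in V_t$ has at most two neighbours in $V_0\cup\dots\cup V_{t-1}$. These neighbours are the \emph{parents} of $v$.
\end{defin}

\begin{defin}\label{def:foldable}
A graph $H$ is \emph{$k$-foldable} if it has a family of disjoint pairs of non-adjacent vertices, each pair with a common neighbour, such that the following holds. Identifying the two vertices of each pair, and merging parallel edges, gives a $k$-layered graph $H_0$ in which all identified vertices lie in $V_0$.
\end{defin}

We show in this section that sparse subcubic graphs are foldable. We begin with two simple observations.

\begin{lemma}\label{lem:pieces}
Let $M$ be a positive integer. The vertex set of a connected subcubic graph with at least $M$ vertices can be partitioned into connected sets of size between $M$ and $3M$.
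\end{lemma}

\begin{proof}
Root a spanning tree at a leaf. While at least $M$ vertices remain, remove a smallest set of at least $M$ vertices that consists of a vertex and all its remaining descendants. Such a set has fewer than $2M$ vertices. At the end, add what is left to the last set removed.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $H$ be subcubic, let $U$ be an independent set, and let $R\subseteq V(H)\setminus U$. Suppose that in $H-U$ every vertex is within distance $t$ of $R$. Then $V(H)$ has a partition into independent sets $V_0=U,V_1,\dots,V_{4t+4}$ in which every vertex outside $R$ has at most two neighbours in earlier sets.
\end{lemma}

\begin{proof}
Take a proper vertex-colouring $\chi\colon V(H)\to\{1,2,3,4\}$. Put each $v\notin U$ in the set with index $4(t-\operatorname{dist}_{H-U}(v,R))+\chi(v)$. A vertex outside $U\cup R$ has a neighbour that is closer to $R$, and this neighbour lies in a later set.
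\end{proof}

Giving two neighbours of a vertex the same image, and ordering the other vertices towards that vertex, is the idea of Lov\'asz's proof of Brooks' theorem~\cite{Lovasz}. To bound the number of layers we have to use it in many places at once.

\begin{lemma}\label{lem:fold}
There are absolute constants $M$ and $k$ with the following property. If $H$ is subcubic and $e(A)\le|A|$ for every set $A$ of at most $M$ vertices, then $H$ is $k$-foldable.
\end{lemma}

\begin{proof}
Every ball of radius $32$ in $H$ has fewer than $B=2^{34}$ vertices. Let $M=B^2$. Call a vertex \emph{low} if its degree in $H$ is at most two. Let $S$ be a maximal set of vertices that have degree three, lie in no triangle, and are at pairwise distance at least $30$. If a vertex of degree three lies in a triangle, then its third neighbour lies in none, as otherwise some set of at most six vertices would violate the hypothesis. Hence every vertex is within distance $30$ of a low vertex or of $S$.

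Let $Y$ be the set of vertices at distance at least two from $S$. We say that $v\in S$ \emph{touches} a set $C\subseteq Y$ if there is an edge between $N(v)$ and $C$.

We first show that every component $C$ of $H[Y]$ with $|C|<M$ contains a low vertex. Suppose not. Let $b$ be the number of edges leaving $C$, and let $t$ be the number of vertices of $S$ touching $C$. Then $(3|C|-b)/2=e(C)\le|C|$, so $|C|\le b\le6t$. If $t\ge2$ then, being connected, $C$ contains a vertex at each of the distances $2,\dots,14$ from each vertex that touches it. These $13t$ vertices are distinct, a contradiction. So $t=1$, and $C$ is touched by a single vertex $v$. The set $C\cup N(v)\cup\{v\}$ has $|C|+4$ vertices and at least $(3|C|+b)/2+3$ edges, so $|C|+b\le2$. This forces $|C|=b=1$, which is impossible for a vertex of degree three.

By Lemma~\ref{lem:pieces} we can split the components of $H[Y]$ with at least $M$ vertices into connected \emph{pieces} of size between $M$ and $3M$. For a piece $C$, let $C^+$ be the set of vertices within distance $30$ of $C$ in $H[Y]$. Call $C$ \emph{needy} if $C^+$ contains no low vertex. Let $w$ be a vertex of a needy piece $C$. There is a path of length at most $30$ from $w$ to a low vertex or to $S$, and this path must leave $Y$. Its first vertex outside $Y$ is adjacent to some $v\in S$, which touches $C^+$ and is within distance $31$ of $w$. Consequently at least $M/B=B$ vertices of $S$ touch $C^+$. On the other hand, each $v\in S$ touches $C^+$ for at most $B$ pieces $C$, since each such piece meets the ball of radius $32$ around $v$. By Hall's theorem we can assign distinct vertices $v_C\in S$ to the needy pieces so that $v_C$ touches $C^+$.

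For each $v\in S$ choose a neighbour $v^*$, which is adjacent to $C^+$ if $v=v_C$ and is arbitrary otherwise. Let $U$ be the union of the pairs $N(v)\setminus\{v^*\}$ over $v\in S$. This is an independent set. Let $R$ consist of $S$ and the low vertices outside $U$. In $H-U$ every vertex is within distance $3M+32$ of $R$, so Lemma~\ref{lem:distance} applies. After we identify each pair $N(v)\setminus\{v^*\}$, the vertices of $R$ have at most two neighbours altogether. Thus $H$ is $k$-foldable with $k=12M+132$.
\end{proof}

\section{The host graph}\label{sec:host}

The aim of this section is the following Ramsey theorem for layered graphs. It makes no assumption of sparseness.

\begin{theorem}\label{thm:host}
For all $\Delta,k\in\mathbb N$ and $\eps>0$ there is $\delta>0$ such that the following holds for large $n$. Let $F$ be a $k$-layered graph with at most $n$ vertices and maximum degree at most $n^\delta$. Then there is a graph $\Gamma$ with at most $n^{1+\eps}$ edges such that, for every colouring of $\Gamma$, there are a colour $i$ and a set $Z\subseteq V(F)$ of size at most $n^{1-\delta}$ with the following property. Every graph of maximum degree at most $\Delta$ that has a homomorphism of multiplicity at most $n^\delta$ to $F-Z$ has a copy of colour $i$ in $\Gamma$.
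\end{theorem}

Note that this statement remains true when $\delta$ is decreased. The same goes for $\beta$ in Lemma~\ref{lem:bowtie} and for $\delta$ in Lemma~\ref{lem:layers}. Throughout the section we assume, as we may, that $\eps<1$.

\subsection{The bowties}

The next lemma is the heart of the paper. One should think of $R_i$ as the collection of pairs that need a common neighbour in colour $i$. The unsatisfiable formulas in the proof are of the kind used by Chv\'atal and Reed~\cite{CR} for random $2$-SAT. We count them much as one counts odd cycles in locally dense graphs; compare Reiher~\cite{Reiher}.

\begin{lemma}\label{lem:bowtie}
For every $\eps>0$ there is $\beta>0$ such that the following holds for large $N$. Let $R_1$ and $R_2$ be graphs on $[N]$ with maximum degree at most $N^\beta$. Then there are a list assignment $\Lambda$ from $[N]$ to $[N]$ of width at most $N^\eps$, and a bipartite graph $B$ of maximum degree at most $N^\eps$ with parts $[N]$ and $X$, where $|X|\le N^{1+\eps}$, with the following property. For every colouring of $B$ there are a colour $i$ and a map $\sigma$ with $\sigma(a)\in\Lambda(a)$ for all $a\in[N]$, such that
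\begin{enumerate}[label=(\roman*)]
\item for all but at most $N^{1-\beta}$ vertices $a\in[N]$, the vertex $\sigma(a)$ has a neighbour in colour $i$;
\item for all but at most $N^{1-\beta}$ edges $ab$ of $R_i$, the vertices $\sigma(a)$ and $\sigma(b)$ are distinct and have a common neighbour in colour $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=\eps/20$, fix an even integer $j\ge1/\alpha$, and put
\[
\beta=\frac{\alpha}{20j},\qquad \lambda=N^{-\alpha},\qquad \rho=N^{-3\beta},\qquad K=2(8/\rho)^j,\qquad d=\lfloor N^\beta\rfloor+1 .
\]
For large $N$ we have
\begin{equation}\label{eq:constants}
K\lambda\le\rho\qquad\text{and}\qquad \tfrac12(\rho/8)^{4j+2}\ge N^{-\alpha}.
\end{equation}

Let $A$ be the transition matrix of $\lceil\alpha\log_2N\rceil$ steps of the random walk on the graph from Theorem~\ref{thm:expander}. It is symmetric and stochastic, it has at most $16N^{4\alpha}$ non-zero entries in each row, and $\|Af\|_2\le\lambda\|f\|_2$ whenever $f$ has mean zero. In particular its entries are at most $1/N+\lambda\le2\lambda$. Let $\Lambda(a)$ be the support of row $a$ of $A$. This list assignment has width at most $N^\eps$.

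Let $M_i$ be the symmetric stochastic matrix whose off-diagonal entries are $1/d$ on the edges of $R_i$ and $0$ elsewhere. Its diagonal entries are at least $1/d$. Put $P_i=AM_iA$. This matrix is symmetric and stochastic, has at most $N^{9\alpha}$ non-zero entries in each row, and has norm at most $\lambda^2$ on vectors of mean zero. Since $\lambda^{2j}\le N^{-2}$,
\begin{equation}\label{eq:mixing}
\text{every product of at least $j$ factors from $\{P_1,P_2\}$ has all its entries in }\Big[\frac1{2N},\frac2N\Big].
\end{equation}

An \emph{$i$-loop at $y$} is a sequence $y=y_0,y_1,\dots,y_{2j+1}=y$ in $[N]$, with repetitions allowed. Its $t$-th \emph{step} is the pair $(y_{t-1},y_t)$. This step has \emph{type} $i$ if $t$ is odd, and type $3-i$ if $t$ is even. A step of type $h$ has weight $P_h(y_{t-1},y_t)$, and the weight of a loop is the product of the weights of its steps. By~\eqref{eq:mixing}, the total weight of the $i$-loops at $y$ lies between $1/(2N)$ and $2/N$. A \emph{bowtie} consists of a $1$-loop and a $2$-loop at the same point. To generate a \emph{random bowtie}, choose $y\in[N]$ uniformly, and then choose the two loops at $y$ independently, with probabilities proportional to their weights.

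Take $m=\lceil N^{1+15\alpha}\rceil$ independent random bowties. For each of them, put a vertex in $X$ and join it to all points of the bowtie. This defines $B$. The vertices of $X$ have degree at most $4j+2$. For fixed $i$, $t$ and $u$, the total weight of the $i$-loops with $y_t=u$, over all base points, is a diagonal entry of a product as in~\eqref{eq:mixing}. Hence the $i$-loop of a random bowtie has $y_t=u$ with probability at most $\frac1N\cdot2N\cdot\frac2N=\frac4N$. By Lemma~\ref{lem:chernoff} and a union bound, w.h.p.\ $B$ has maximum degree at most $N^{16\alpha}\le N^\eps$.

Call a function $f\colon[N]\to[0,K]$ of mean $1$ a \emph{density}. Call a symmetric subset $E_i$ of the support of $P_i$ \emph{thick} if
\[
\sum_{(y,z)\in E_i}f(y)P_i(y,z)f(z)\ge\rho N\qquad\text{for every density $f$.}
\]
A loop or bowtie \emph{follows} $(E_1,E_2)$ if its steps of type $1$ lie in $E_1$ and its steps of type $2$ lie in $E_2$.

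\begin{claim}\label{claim:thick}
With high probability, every pair $(E_1,E_2)$ of thick sets is followed by one of the $m$ bowties.
\end{claim}

\begin{proof}
Fix thick sets $E_1$ and $E_2$, and let $Q_i$ be obtained from $P_i$ by replacing the entries outside $E_i$ by zero. Starting from $U=[N]$, repeatedly delete a point $y\in U$ such that $\sum_{z\in U}Q_i(y,z)<\rho/8$ for some $i$. Suppose that more than $N/2$ points are deleted. Then the points of some set $D$ of size at least $N/4$ are deleted on account of the same $i$, and by symmetry $\sum_{y,z\in D}Q_i(y,z)<|D|\rho/4$. The density $f=\frac N{|D|}\mathbf 1_D$ now contradicts the thickness of $E_i$. So the final set $U$ has at least $N/2$ points.

Fix $y\in U$ and $i\in\{1,2\}$. Let $w$ be row $y$ of $(Q_iQ_{3-i})^{j/2}$, and let $s$ be the sum of its entries. Considering only walks inside $U$ shows that $s\ge(\rho/8)^j$. By~\eqref{eq:mixing} the entries of $w$ are at most $2/N$, so $Nw/s$ is a density. The types of the steps of an $i$-loop read the same in both directions, and the middle step has type $i$ because $j$ is even. Hence the $i$-loops at $y$ that follow $(E_1,E_2)$ have total weight
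\[
wQ_iw^{\mathsf T}\ge (s/N)^2\rho N=s^2\rho/N .
\]
A random $i$-loop at $y$ therefore follows $(E_1,E_2)$ with probability at least $s^2\rho/2\ge(\rho/8)^{2j+1}$. By~\eqref{eq:constants}, a random bowtie does so with probability at least $N^{-\alpha}$. The probability that none of the $m$ bowties does is at most $\exp(-N^{1+14\alpha})$, and there are at most $4^{N^{1+9\alpha}}$ pairs $(E_1,E_2)$.
\end{proof}

Fix an outcome that satisfies Claim~\ref{claim:thick} and the degree bound, and consider any colouring of $B$. Let $E_i$ be the set of pairs $(y,z)$ in the support of $P_i$ for which there is no $x\in X$ such that $xy$ and $xz$ are both edges of colour $i$. Here $y=z$ is allowed.

Suppose that both $E_1$ and $E_2$ are thick, and let $x\in X$ correspond to a bowtie that follows $(E_1,E_2)$. Let $y$ be its base point, let $i$ be the colour of $xy$, and let $y_0,\dots,y_{2j+1}$ be its $i$-loop. The first step lies in $E_i$, so $xy_1$ has colour $3-i$. The second step lies in $E_{3-i}$, so $xy_2$ has colour $i$. The colours keep alternating, and so $xy_{2j+1}$ has colour $3-i$. This is absurd, as $y_{2j+1}=y$. Thus there are a colour $i$ and a density $f$ with
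\begin{equation}\label{eq:thin}
\sum_{(y,z)\in E_i}f(y)P_i(y,z)f(z)<\rho N .
\end{equation}

Call $a\in[N]$ \emph{poor} if $(Af)(a)<1/2$. Since $\|Af-\mathbf 1\|_2^2\le\lambda^2\|f-\mathbf 1\|_2^2\le\lambda^2KN$, at most $4\lambda^2KN\le4\rho N$ points are poor. For poor $a$ choose $\sigma(a)\in\Lambda(a)$ arbitrarily. For the other $a$, independently, let $\sigma(a)=y$ with probability
\[
\frac{A(a,y)f(y)}{(Af)(a)}\le2A(a,y)f(y)\le4K\lambda\le4\rho .
\]

We bound the expected number of exceptions in (i) and (ii) together. The poor points and their incident edges account for at most $4d\rho N$ exceptions. Among the other edges $ab$ of $R_i$, the expected number with $\sigma(a)=\sigma(b)$ is at most $4d\rho N$. Now put
\[
p(a,b)=4\sum_{(y,z)\in E_i}A(a,y)f(y)\,A(b,z)f(z).
\]
If $ab$ is an edge of $R_i$ with neither end poor, then $(\sigma(a),\sigma(b))$ lies in the support of $P_i$. So these two vertices lack a common neighbour in colour $i$ with probability at most $p(a,b)$. If $a$ is not poor, then $\sigma(a)$ lacks a neighbour in colour $i$ with probability at most $p(a,a)$, because in that event $\sigma(a)$ and an independent copy of it form a pair in $E_i$. Finally $dM_i(a,b)\ge1$ whenever $a=b$ or $ab$ is an edge of $R_i$, and by~\eqref{eq:thin},
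\[
\sum_{a,b}dM_i(a,b)\,p(a,b)=4d\sum_{(y,z)\in E_i}f(y)P_i(y,z)f(z)<4d\rho N .
\]
Hence some choice of $\sigma$ has at most $12d\rho N\le N^{1-\beta}$ exceptions.
\end{proof}

\subsection{Adding the layers}

Lemma~\ref{lem:bowtie} lets us add one layer, in a colour chosen by the adversary. We therefore keep track of two target graphs, one for each colour.

\begin{lemma}\label{lem:layers}
For all integers $k_1,k_2\ge0$ and every $\eps>0$ there is $\delta>0$ such that the following holds for large $n$. Let $F_1$ and $F_2$ be vertex-disjoint graphs, each with at most $n$ vertices and maximum degree at most $n^\delta$, where $F_i$ is $k_i$-layered. Then there are a graph $G$ with at most $n^{1+\eps}$ vertices and maximum degree at most $n^\eps$, and a list assignment $L$ from $V(F_1)\cup V(F_2)$ to $V(G)$ of width at most $n^\eps$, with the following property. For every colouring of $G$ there are a colour $i$ and a map $\varphi$ with $\varphi(v)\in L(v)$ for all $v\in V(F_i)$, which sends all but at most $n^{1-\delta}$ edges of $F_i$ to edges of colour $i$.
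\end{lemma}

\begin{proof}
We use induction on $k_1+k_2$. If some $k_i$ is zero, then $F_i$ has no edges. In this case we take the empty graph on $V(F_1)\cup V(F_2)$, with $L(v)=\{v\}$.

Now let $k_1,k_2\ge1$. Let $\beta\le\eps/10$ be given by Lemma~\ref{lem:bowtie} for $\eps/10$, and put $\gamma=\beta/10$. Choose $\delta\le\gamma$ so that the statement holds for $(k_1-1,k_2)$ and for $(k_1,k_2-1)$, with $\gamma$ and $2\delta$ in place of $\eps$ and $\delta$. Call the vertices in the last layer of $F_i$ its \emph{top} vertices, and let $F_i^-$ be obtained by deleting them. Let $(G_1,L_1)$ be given by induction for $(F_1^-,F_2)$, and $(G_2,L_2)$ for $(F_1,F_2^-)$. By adding isolated vertices, we may assume that $G_1$ and $G_2$ both have vertex set $[N]$, where $N=\lfloor n^{1+\gamma}\rfloor$.

Form $R_i$ from $G_i$ as follows. For each top vertex of $F_i$ with two parents $u$ and $u'$, add all edges $ab$ with $a\in L_i(u)$, $b\in L_i(u')$ and $a\ne b$. The maximum degree of $R_i$ is at most $n^\gamma+n^{2\gamma+\delta}\le N^\beta$. Apply Lemma~\ref{lem:bowtie} to obtain $\Lambda$ and $B$, and write $D=N^{\eps/10}\le n^{\eps/9}$. Let $G$ be obtained from $B$ by adding, for each edge $ab$ of $G_1\cup G_2$, all edges $yz$ with $y\in\Lambda(a)$, $z\in\Lambda(b)$ and $y\ne z$. Then $G$ has at most $N+ND\le n^{1+\eps}$ vertices, and its maximum degree is at most $D+2n^\gamma D^2\le n^\eps$.

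Let $L(v)$ be the union of the sets $\Lambda(L_i(v))$ over those $i$ for which $L_i(v)$ is defined. There is always at least one such $i$. If $v$ is a top vertex of $F_i$, we also add to $L(v)$ all neighbours in $B$ of the vertices in $\Lambda(L_i(u))$, for each parent $u$ of $v$. The width of $L$ is at most $4n^{\gamma+\delta}D^2\le n^\eps$.

Consider a colouring of $G$, and let $i$ and $\sigma$ be given by Lemma~\ref{lem:bowtie}. Give each edge $ab$ of $G_i$ the colour of $\sigma(a)\sigma(b)$ if $\sigma(a)\ne\sigma(b)$, and an arbitrary colour otherwise. By induction we obtain a map $\psi$ that respects the lists $L_i$ and fails on at most $n^{1-2\delta}$ edges, either for $F_{3-i}$ in colour $3-i$, or for $F_i^-$ in colour $i$. Put $\varphi=\sigma\circ\psi$. Each edge of $G_i$ is the image under $\psi$ of at most $n^{\gamma+\delta}$ edges, so $\varphi$ fails on at most $n^{\gamma+\delta}N^{1-\beta}$ further edges.

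In the second case we still have to define $\varphi(v)$ for each top vertex $v$ of $F_i$. If $v$ has parents, then $\psi$ maps them to a single vertex or to an edge of $R_i$. If this vertex or edge is not one of the exceptions in Lemma~\ref{lem:bowtie}, then the images of the parents under $\varphi$ have a common neighbour in $B$ in colour $i$. That neighbour belongs to $L(v)$, and we take it as $\varphi(v)$. For all other top vertices we choose $\varphi(v)\in L(v)$ arbitrarily. Each of the at most $2N^{1-\beta}$ exceptions affects at most $n^{\gamma+\delta}$ top vertices, and each of these has at most two edges.

In both cases, the number of edges on which $\varphi$ fails is at most
\[
n^{1-2\delta}+5n^{\gamma+\delta}N^{1-\beta}\le n^{1-2\delta}+5n^{1-7\gamma}\le n^{1-\delta}.\qedhere
\]
\end{proof}

\subsection{From homomorphisms to copies}

The following lemma is a variant of dependent random choice; see~\cite{FS} for that method. We choose a random representative in each class of a blow-up. The vertices of $H$ start at these representatives and are then moved apart one at a time.

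\begin{lemma}\label{lem:blowup}
For every $\Delta\in\mathbb N$ there is $C\in\mathbb N$ such that the following holds for every large integer $D$ and every graph $G$ of maximum degree at most $D$. For every colouring of $G\{D^C\}$ there are a colouring of $G$ and a set $Z\subseteq V(G)$ of size at most $v(G)/D^3$ with the following property. If a graph $H$ of maximum degree at most $\Delta$ has a homomorphism of multiplicity at most $D$ to the subgraph of colour $i$ in $G-Z$, then $G\{D^C\}$ contains a copy of $H$ of colour $i$.
\end{lemma}

\begin{proof}
Let $\theta_0=D^{-\Delta-4}$, and let $\theta_j=\theta_{j-1}^{\Delta+2}$ for $1\le j\le\Delta+1$. Define $C$ and $s$ by $s=D^C=D^2/\theta_{\Delta+1}$. Let $c$ be the given colouring. Suppose that $p\in V_x$, and that $\mathbf p=(p_1,\dots,p_t)$ is a sequence of $t\le\Delta$ neighbours of $p$. Put
\[
T(p,\mathbf p)=\{p'\in V_x: c(p'p_h)=c(pp_h)\text{ for all }h\in[t]\}.
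\]
For fixed $\mathbf p$, these sets partition $V_x$ into at most $2^\Delta$ parts. So a uniformly random $p\in V_x$ satisfies $|T(p,\mathbf p)|<\theta_js$ with probability at most $2^\Delta\theta_j$.

Choose representatives $\omega(x)\in V_x$ uniformly and independently. A \emph{test at $x$} consists of an index $j\in[\Delta+1]$, a sequence $x_1,\dots,x_t$ of $t\le\Delta$ not necessarily distinct neighbours of $x$, and a set $I\subseteq[t]$. Given $\omega$, the \emph{risk} of the test is the probability that $|T(\omega(x),\mathbf p)|<\theta_js$, where the $p_h\in V_{x_h}$ with $h\in I$ are uniform and independent, and $p_h=\omega(x_h)$ for $h\notin I$. As $\omega(x)$ is independent of $\mathbf p$, the expected risk is at most $2^\Delta\theta_j$. By Markov's inequality, the risk exceeds $\theta_{j-1}^{\Delta+1}$ with probability at most $2^\Delta\theta_0$. Let $Z$ be the set of $x$ at which this happens for some test. There are $O(D^\Delta)$ tests at each vertex, so we can fix $\omega$ with $|Z|\le v(G)/D^3$. Give each edge $xy$ of $G$ the colour $c(\omega(x)\omega(y))$.

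Let $\varphi$ be a homomorphism as in the statement. Partition $V(H)$ into independent sets $U_1,\dots,U_{\Delta+1}$. We embed the vertices one at a time, going through these sets in order, and we place $v$ at a point $\psi(v)\in V_{\varphi(v)}$. To $v\in U_j$ we associate the test at $\varphi(v)$ with index $j$, whose sequence lists the images under $\varphi$ of the neighbours of $v$, and whose set $I$ marks the neighbours in $U_1\cup\dots\cup U_{j-1}$. Until $v$ is embedded, let $r(v)$ be the risk of this test conditioned on the points already chosen for neighbours of $v$. If $t$ such points have been chosen, we maintain that
\[
r(v)\le\theta_{j-1}^{\Delta+1}(2\Delta/\theta_{j-1})^t .
\]
This holds at the start because $\varphi(v)\notin Z$. It implies that $r(v)\le(2\Delta)^\Delta\theta_0<1$.

Suppose that $u\in U_j$ is the next vertex. No randomness is left in its test, so $r(u)=0$. Thus the set $T_u=T(\omega(\varphi(u)),\mathbf p)$ has at least $\theta_js$ elements, where $\mathbf p$ consists of the points $\psi(v)$ for the earlier neighbours $v$ of $u$ and the points $\omega(\varphi(v))$ for the later ones. Consider a later neighbour $v\in U_{j'}$. By Markov's inequality, at most $\theta_js/(2\Delta)$ choices of $\psi(u)$ would multiply $r(v)$ by more than $2\Delta/\theta_j$, and this factor is at most $2\Delta/\theta_{j'-1}$. After excluding these choices for all later neighbours, at least $\theta_js/2>D$ points of $T_u$ remain. One of them is unoccupied, and we take it as $\psi(u)$.

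Finally, let $uv$ be an edge of $H$ with $u$ embedded before $v$. Using first $\psi(v)\in T_v$ and then $\psi(u)\in T_u$, we get
\[
c\big(\psi(u)\psi(v)\big)=c\big(\psi(u)\,\omega(\varphi(v))\big)=c\big(\omega(\varphi(u))\,\omega(\varphi(v))\big)=i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
Let $C$ be given by Lemma~\ref{lem:blowup}, and put $\gamma=\eps/(10C)$. Choose $\delta\le\gamma$ so that Lemma~\ref{lem:layers} holds for $k_1=k_2=k$, with $\gamma$ and $2\delta$ in place of $\eps$ and $\delta$. Apply that lemma to two copies of $F$ to obtain $G$. Let $D=\lceil n^{2\gamma}\rceil$ and $\Gamma=G\{D^C\}$. Then $e(\Gamma)\le n^{1+2\gamma}D^{2C}\le n^{1+\eps}$.

Given a colouring of $\Gamma$, Lemma~\ref{lem:blowup} provides a colouring of $G$ and a set $Z_G\subseteq V(G)$ of size at most $n^{1-5\gamma}$. Lemma~\ref{lem:layers} then provides a colour $i$ and a map $\varphi\colon V(F)\to V(G)$, of multiplicity at most $n^\gamma$. Let $Z$ consist of $\varphi^{-1}(Z_G)$ and one end of each edge that is not sent to an edge of colour $i$. Then $|Z|\le n^{1-4\gamma}+n^{1-2\delta}\le n^{1-\delta}$. Composing $\varphi$ with a homomorphism to $F-Z$ of multiplicity at most $n^\delta$ gives a homomorphism of multiplicity at most $D$ to the subgraph of colour $i$ in $G-Z_G$. Lemma~\ref{lem:blowup} now gives the required copy.
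\end{proof}

\section{The proof}\label{sec:proof}

It remains to deal with the exceptional set in Theorem~\ref{thm:host}. For this we construct a layered graph that is fault tolerant for $H$, in the spirit of Alon and Chung~\cite{AC}.

\begin{prop}\label{prop:tolerant}
For all integers $\Delta\ge3$ and $k\ge1$ and every $0<\delta<1$, there is $\eta>0$ such that the following holds for large $n$. Let $H$ be an $\eta$-sparse, $k$-foldable graph with $n$ vertices and maximum degree at most $\Delta$. Then there is a $(k+3)$-layered graph $F$, with at most $n^{1+\delta}$ vertices and maximum degree at most $n^\delta$, such that for every set $Z$ of at most $n^{1-\delta}$ vertices of $F$ there is a homomorphism $H\to F-Z$ of multiplicity $O(1)$.
\end{prop}

In the next two subsections we fix $\Delta$, $k$, $\delta$ and $H$ as in the proposition, where
\[
\ell=\lceil5/\delta\rceil+1,\qquad p=4\ell+4,\qquad R=p+k+2,\qquad b=2R+2,\qquad \eta=\min\Big\{\frac\delta2,\frac1{4b}\Big\}.
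\]
We also put $q=\lceil n^{1/(\ell-1)}\rceil$, so that $n\le q^{\ell-1}=O(n)$ and $q\le2n^{\delta/5}$.

\subsection{Routing in a faulty network}

For an alphabet $\Sigma$, we define a graph $Q(\Sigma)$ by subdividing the de Bruijn graph and attaching triangles. By a \emph{word} we mean an element of $\Sigma^\ell$. For each word $w$, the graph contains a triangle on three vertices $w,w',w''$, all of which have \emph{label} $w$. For each sequence $x_0x_1\dots x_\ell\in\Sigma^{\ell+1}$ it contains one more vertex, called a \emph{link}. This vertex is adjacent to the words $x_0\dots x_{\ell-1}$ and $x_1\dots x_\ell$, and its label is $x_1\dots x_\ell$. Every map between alphabets induces a homomorphism between the corresponding graphs, and this homomorphism acts on labels letter by letter.

Let $Q=Q(\mathbb Z_q)$. This graph has $O(nq^2)$ vertices and maximum degree at most $2q+2$. It is $2$-layered: the words form $V_0$, the links and the vertices $w'$ form $V_1$, and the vertices $w''$ form $V_2$.

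To the vertices $r$ of $H$ we assign distinct words $a_r\in\mathbb Z_q^\ell$ whose letters sum to zero. We call these words \emph{anchors}. Suppose that some set $\mathcal Z$ of at most $n$ words is declared \emph{faulty}. An anchor is \emph{safe} if, for each $0\le h<\ell$, at most $q^{h-1}$ faulty words begin with its last $\ell-h$ letters. In particular a safe anchor is not faulty. For each $h$, at most $|\mathcal Z|/q^{h-1}$ sequences of $\ell-h$ letters violate this condition, and each of them ends at most $q^h$ anchors. So at most $\ell q|\mathcal Z|$ anchors are unsafe.

\begin{lemma}\label{lem:routing}
Let $W\subseteq V(H)$ with $|W|\le n^{1-\eta}$. Let $J$ be a graph of maximum degree at most $\Delta$ obtained from $H[W]$ by attaching pendant paths of length $p$ to vertices of $W$, and assign distinct safe anchors to the free ends of these paths. Then there is a homomorphism $J\to Q$ of multiplicity $O(1)$ that sends each free end to its anchor and uses no vertex with a faulty label.
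\end{lemma}

\begin{proof}
We first show that $H[W]$ can be built from the empty graph by the following operations:
\begin{enumerate}[label=(\alph*)]
\item add a vertex with at most one existing neighbour;
\item add a cycle with fewer than $p$ vertices as a new component;
\item join two existing vertices, not necessarily distinct, by a path of length $p$ with new internal vertices.
\end{enumerate}
Suppose that $H'$ is a non-empty induced subgraph of $H[W]$ in which none of these operations can be undone. Then $H'$ has minimum degree at least two, no component of $H'$ is a cycle, and no path in $H'$ consists of $p-1$ vertices of degree two. Let $m>0$ be the sum of those degrees in $H'$ that are at least three. Then $v(H')\le m/3+(p-2)m/2\le pm/2$, and so $e(H')-v(H')\ge m/6\ge v(H')/(3p)>\eta\, v(H')$. This contradicts the sparseness of $H$. Having built $H[W]$, we obtain $J$ by adding the free ends and applying (c) once for each pendant path.

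Following this construction, we define a homomorphism from $J$ to $Q(\Sigma)$, where $\Sigma$ consists of $\mathbb Z_q$ and a supply of formal variables. A \emph{move} from a word $w$ leads to the link $w\xi$, where $\xi$ is a new variable. A move from any other vertex leads to the word that is its label. Every move follows an edge of $Q(\Sigma)$.

Send each free end to its anchor. In operation (a), if the new vertex has an existing neighbour, make one move from the image of that neighbour. Otherwise send it to a word made of $\ell$ new variables. In operation (b), map the cycle to the triangle of a word made of $\ell$ new variables. In operation (c), work inwards from both ends of the path. On each side make at most one move to reach a word. Then make $2\ell$ further moves, using the same new variables $\xi_1,\dots,\xi_\ell$ on both sides. Both walks arrive at the word $\xi_1\dots\xi_\ell$. There remain two, three or four edges of the path, and we map them to a closed walk on the triangle of that word.

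By the label of a vertex of $J$ we mean the label of its image, and the \emph{rank} of a label is the number of variables in it. No label contains a variable twice. A label of rank $h<\ell$ consists of the last $\ell-h$ letters of a safe anchor followed by $h$ variables, and each anchor gives rise to at most one label of that rank. Only the free ends have labels of rank $0$. Since the letters of an anchor sum to zero, and since $v(J)\le n\le q^{\ell-1}$, we have the following.
\begin{equation}\label{eq:prefix}
\text{For $1\le h\le\ell$, at most $q^{h-1}$ labels of rank $h$ begin with any given $\ell-h$ letters.}
\end{equation}

Moreover, each variable $\xi$ occurs in the labels of only $O(1)$ vertices. Indeed, suppose that $\xi$ occurs in the label of a vertex $v$ that was added after the operation introducing $\xi$. Then the image of $v$ was obtained by a move from the image of a neighbour whose label also contains $\xi$. One of any two consecutive moves deletes the first letter of the label, so $\xi$ cannot survive $2\ell$ moves. Hence $v$ is within distance $2\ell$ of one of the fewer than $p$ vertices added by that operation.

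Now substitute independent uniform elements of $\mathbb Z_q$ for the variables. This gives a homomorphism $J\to Q$. We wish to avoid two kinds of events: that a label of positive rank becomes faulty, and that two labels of positive rank with no common variable become equal. An event of the first kind has probability at most $1/q$, because the anchors are safe and $|\mathcal Z|\le q^{\ell-1}$. For the second kind, fix a label and condition on its value. By~\eqref{eq:prefix}, at most $q^{h-1}$ labels of rank $h$ can take this value, and each one that shares no variable with our label does so with probability at most $q^{-h}$. So the events involving any one label have total probability at most $(\ell+1)/q$, and those involving any one variable have total probability $O(1/q)$. Each event uses at most $2\ell$ variables, and so by Lemma~\ref{lem:LLL} some substitution avoids them all.

Under this substitution no label is faulty. Among the vertices of $J$ with a given image, at most one is a free end, and the labels of any two of the others had a common variable. Hence there are $O(1)$ such vertices.
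\end{proof}

\subsection{Repairing the embedding}

\begin{proof}[Proof of Proposition~\ref{prop:tolerant}]
Let $H_0$ be as in Definition~\ref{def:foldable}, and let $\pi\colon H\to H_0$ be the identification map. We obtain $F$ by adding vertices to $Q$. Go through the vertices $x$ of $H_0$ layer by layer, and define a list $L(x)$ consisting of the following vertices.
\begin{itemize}
\item The vertices $a_r$ and $a_r'$ of $Q$, for every $r\in V(H)$ within distance $R$ of $\pi^{-1}(x)$.
\item For each way of choosing one element from the list of each parent of $x$, a new vertex joined to the chosen elements. We call these vertices the \emph{clones} of $x$. A vertex without parents has exactly one clone.
\end{itemize}
Placing the clones of the vertices of layer $t$ in layer $t+3$ shows that $F$ is $(k+3)$-layered. By induction on the layers, $L$ has width $O(1)$. Hence $F$ has $O(nq^2)\le n^{1+\delta}$ vertices and maximum degree $2q+O(1)\le n^\delta$.

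Let $Z\subseteq V(F)$ with $|Z|\le n^{1-\delta}$, and declare the labels of the vertices in $Z\cap V(Q)$ faulty. Let $W_0$ be the set of vertices $v\in V(H)$ such that $a_v$ is unsafe or $L(\pi(v))$ meets $Z$. Then $|W_0|=O(q|Z|)=O(n^{1-4\delta/5})$.

\medskip\noindent\emph{Step 1: enlarging the damaged set.} We use a standard closure argument; compare~\cite[Section~2]{AB}. Start with $W=W_0$. As long as there is a set $A$ of at most $b$ vertices outside $W$ with $e(W\cup A)>e(W)+|A|$, add $A$ to $W$. After $t$ additions we have $|W|\le|W_0|+bt$ and $e(W)\ge|W|-|W_0|+t$. If $t$ reached $2|W_0|+1$, we would have $|W|\le n^{1-\eta}$ and $e(W)-|W|\ge|W_0|+1>\eta|W|$, contradicting sparseness. So the process stops with $|W|\le n^{1-\eta}$.

Define the \emph{depth} of a vertex of $H$ as its distance from $W$, which may be infinite. For each vertex of depth $t$, where $1\le t\le R+1$, mark one edge joining it to a vertex of depth $t-1$. Following marked edges down from such a vertex, we reach a vertex of depth one, which we call its \emph{root}.

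Every edge $uv$ whose ends have depth at most $R+1$ is either marked or contained in $W$. Otherwise, let $A$ be the set of vertices outside $W$ on the marked paths from $u$ and $v$ to $W$. Then $|A|\le b$, and adding $A$ to $W$ brings $|A|$ marked edges as well as $uv$, so the process would not have stopped.

\medskip\noindent\emph{Step 2: mapping the surroundings of $W$ to $Q$.} Take the images under $\pi$ of all vertices of depth at most $p$, close this set under taking parents in $H_0$, and let $T\subseteq V(H)$ be the preimage of the result. A chain of parents has at most $k$ edges. Only its last vertex can be an identified pair, and the two vertices of such a pair are at distance two in $H$. So every vertex of $T$ has depth at most $p+k+2=R$.

Form $J$ from $H[W]$ by attaching, for each vertex $r$ of depth one, a pendant path $r_0r_1\dots r_p$, where $r_0$ is the unique neighbour of $r$ in $W$. The anchor $a_r$ is safe, as $r\notin W_0$, and we assign it to $r_p$. Let $\psi\colon J\to Q$ be given by Lemma~\ref{lem:routing}. Put $\varphi=\psi$ on $W$. For $v\in T$ with depth $t\ge1$ and root $r$, put
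\[
\varphi(v)=\begin{cases}\psi(r_t)&\text{if $t\le p$,}\\ a_r&\text{if $t\ge p$ and $t-p$ is even,}\\ a_r'&\text{if $t\ge p$ and $t-p$ is odd.}\end{cases}
\]
By Step 1, this is a homomorphism from $H[T]$ to $Q$. It uses no faulty label, so it avoids $Z$. Its multiplicity is $O(1)$, since each root has $O(1)$ vertices of $T$ attached to it and the anchors are distinct. Also $\varphi(v)\in L(\pi(v))$ for every $v\in T$ of depth at least $p$.

\medskip\noindent\emph{Step 3: mapping the remaining vertices to clones.} We go through the vertices $x$ of $H_0$ outside $\pi(T)$ layer by layer, and send all of $\pi^{-1}(x)$ to one clone of $x$. If $x$ has no parents, we use its only clone.

Otherwise $\pi^{-1}(x)$ is a single vertex $v$. We claim that for each parent $y$ of $x$, the neighbours of $v$ in $\pi^{-1}(y)$ have one and the same image, which lies in $L(y)$. If $y\notin\pi(T)$, this holds by construction. Suppose that $y\in\pi(T)$. Since $v\notin T$, the depth of $v$ is greater than $p$, and it is at most $R+1$. So the neighbours in question have depth at least $p$, and they are joined to $v$ by marked edges. Hence they have the same root, and their depths have the same parity. The claim now follows from the definition of $\varphi$ on $T$. Let $\varphi(v)$ be the clone of $x$ that corresponds to these elements of the lists of its parents.

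Let $uv$ be an edge of $H$ not contained in $T$, with $\pi(u)$ a parent of $\pi(v)$. Since $\pi(T)$ is closed under taking parents, we have $v\notin T$. So $\varphi(v)$ was chosen adjacent to $\varphi(u)$, and $\varphi$ is a homomorphism. Each clone is used at most twice. Finally, if $v\notin T$ then $v\notin W_0$, so $\varphi(v)\in L(\pi(v))$ lies outside $Z$.
\end{proof}

\subsection{Embedding the cubic graph}

Combining Proposition~\ref{prop:tolerant} with Theorem~\ref{thm:host} gives a statement for all bounded degrees.

\begin{theorem}\label{thm:general}
For all integers $\Delta\ge3$ and $k\ge1$ and every $\eps>0$, there is $\eta>0$ such that the following holds for large $n$. Every $\eta$-sparse, $k$-foldable graph $H$ with $n$ vertices and maximum degree at most $\Delta$ satisfies $\hat r(H)\le n^{1+\eps}$.
\end{theorem}

\begin{proof}
We may assume that $\eps<1$. Choose $\delta\le\eps/2$ so that Theorem~\ref{thm:host} holds for $\Delta$, $k+3$ and $\eps/3$, with $2\delta$ in place of $\delta$. Let $\eta$ and $F$ be given by Proposition~\ref{prop:tolerant}. Apply Theorem~\ref{thm:host} to $F$, with $m=\lfloor n^{1+\delta}\rfloor$ in place of $n$. The resulting graph $\Gamma$ has at most $m^{1+\eps/3}\le n^{1+\eps}$ edges. For every colouring of $\Gamma$, the exceptional set $Z$ has size at most $m^{1-2\delta}\le n^{1-\delta}$. So there is a homomorphism $H\to F-Z$ of multiplicity $O(1)\le m^{2\delta}$, and $\Gamma$ contains a monochromatic copy of $H$.
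\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $M$ and $k$ be the constants of Lemma~\ref{lem:fold}, and let $\eta$ be given by Theorem~\ref{thm:general} for $\Delta=3$, $k$ and $\eps$. Decreasing $\eta$ only strengthens the assumption of sparseness, so we may take $\eta<1/M$. Then for large $n$, every set $A$ of at most $M$ vertices of $H$ spans fewer than $|A|+1$ edges. By Lemma~\ref{lem:fold} the graph $H$ is $k$-foldable, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Clearly $\hat r(H)\ge e(H)\ge n$. By Lemma~\ref{lem:random-sparse} and Theorem~\ref{thm:sparse}, for each fixed $\eps>0$ we have $\hat r(H)\le n^{1+\eps}$ w.h.p. Now let $\eps$ tend to zero sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Apply Lemma~\ref{lem:pieces} with $M=\lceil2/\eps\rceil$, and let $S$ contain one vertex from each part. Then $|S|\le\eps n/2$, and every vertex is within distance $3M$ of $S$. By Lemma~\ref{lem:distance} with $U=\varnothing$, the graph $F=H-S$ is $(12M+4)$-layered. Let $\Gamma$ be given by Theorem~\ref{thm:host} with $\Delta=3$. Using the identity homomorphism, we see that every colouring of $\Gamma$ contains a monochromatic copy of $F-Z'$ for some set $Z'$ of size at most $n^{1-\delta}\le\eps n/2$. Take $Z=S\cup Z'$.
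\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the size-Ramsey number of a typical cubic graph is $n^{1+o(1)}$, although a graph containing most cubic graphs needs $\Omega(n^{4/3})$ edges. The worst case remains open, and with it the conjecture of R\"odl and Szemer\'edi. By Theorem~\ref{thm:approx}, the difficulty lies in the last $o(n)$ vertices. A natural test case is a disjoint union of about $\sqrt n$ independent random cubic graphs, each on about $\sqrt n$ vertices. Here the exceptional set can contain a whole component, which our network cannot accommodate. We also do not know whether the size-Ramsey number of a random cubic graph is linear.

Theorem~\ref{thm:general} applies to some graphs of larger degree. Fix $d\ge3$, and let $H$ be obtained from a random $d$-regular graph $H'$ by subdividing every edge once. Then $H$ is $1$-layered. A set $S\subseteq V(H)$ spans at most $|S\setminus V(H')|+e_{H'}(S\cap V(H'))$ edges, so Lemma~\ref{lem:random-sparse} shows that $H$ is w.h.p.\ $\eta$-sparse for every fixed $\eta>0$. Hence $\hat r(H)=v(H)^{1+o(1)}$ w.h.p. This may be compared with the bound $O(v(H)^{3/2})$ of Dragani\'c, Krivelevich and Nenadov~\cite{DKN}, which holds for every $H'$ of bounded degree.

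Our proof uses both that there are two colours and that each vertex has at most two parents. Together these facts allow the unsatisfiable formulas in Lemma~\ref{lem:bowtie} to be barely denser than a tree. We do not know whether Theorem~\ref{thm:random} holds for three colours, or for random $4$-regular graphs. It would be particularly interesting to decide whether there is a fixed degree $d$ for which random $d$-regular graphs have size-Ramsey number at least $n^{1+\eps}$.

\end{document}
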